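\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\algtext*{EndWhile}\algtext*{EndIf}\algtext*{EndFor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\obj}{\mathrm{obj}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\poly}{\mathrm{poly}}

\title{Rounding the Cluster LP in Two Phases:\\ A 1.35-approximation for Correlation Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correlation Clustering asks for a partition of a complete graph, with edges labelled $+$ or $-$, that contradicts as few labels as possible. The ratio $1.73$ of Cohen-Addad, Lee, Li and Newman~\cite{CLLN23} was lowered to $1.485$ by Cao et al.~\cite{CCLLNV24} and recently to $1.3865$ by Garc\'ia-Soriano and Schohn~\cite{GS26}. Both improvements round the \emph{cluster LP}, whose integrality gap is at least $4/3$.

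We give a deterministic $(1.35+\eps)$-approximation and show that the gap lies in $[4/3,1.35]$. Earlier algorithms run a set-based and a pivot-based rounding separately and keep the better result. Ours stops the set-based rounding at a fixed time and passes the surviving vertices to a new pivot-based rounding, in which all $+$neighbors of the pivot share one random threshold. The analysis can be checked by hand.
\end{abstract}

\section{Introduction}

Correlation Clustering, due to Bansal, Blum and Chawla~\cite{BBC04}, models the task of grouping objects from pairwise judgements that may be inconsistent. An instance is a complete graph $(V,E^+\uplus E^-)$ on $n$ vertices. A clustering is a partition of $V$. It leaves a $+$edge \emph{unsatisfied} if it separates the endpoints, and a $-$edge unsatisfied if it keeps them together. We wish to minimize the number of unsatisfied edges.

After the first constant ratio in~\cite{BBC04}, Charikar, Guruswami and Wirth~\cite{CGW05} proved APX-hardness and obtained the ratio $4$ from the metric LP. The pivot-based rounding of Ailon, Charikar and Newman~\cite{ACN08} gave $2.5$, and its refinement by Chawla, Makarychev, Schramm and Yaroslavtsev~\cite{CMSY15} gave $2.06$. The metric LP has gap at least $2$, so further progress needed stronger relaxations. Cohen-Addad, Lee and Newman~\cite{CLN22} reached $1.994+\eps$ with the Sherali-Adams hierarchy. Cohen-Addad, Lee, Li and Newman~\cite{CLLN23} reached $1.73+\eps$ by adding preclustering and a set-based rounding.

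Cao, Cohen-Addad, Lee, Li, Newman and Vogl~\cite{CCLLNV24} organized these ideas around the cluster LP, which has a variable for every possible cluster. They solved it approximately, rounded it within $1.485$, and showed that its integrality gap is at least $4/3$.\footnote{Their conference version states $1.437$. The full version reports a gap in that proof and establishes $1.485$.} The best ratio before the present work is $1.3865+\eps$, due to Garc\'ia-Soriano and Schohn~\cite{GS26}. The last two ratios rest on computer verification.

\subsection{Our Results}

\begin{theorem}[Main Result]\label{thm:main}
For every $\eps>0$, Correlation Clustering has a deterministic $(1.35+\eps)$-approximation algorithm that runs in time $2^{\poly(1/\eps)}n^{O(1)}$.
\end{theorem}

We use a known solver for the cluster LP. Our contribution is the rounding.

\begin{theorem}[Rounding]\label{thm:round}
Every feasible solution of the cluster LP can be rounded to a random clustering whose expected cost is at most $1.35$ times the value of the solution. In particular, the integrality gap of the cluster LP lies in $[4/3,1.35]$.
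\end{theorem}

This reduces the distance between the bounds on the gap from about $0.053$ to $1/60$. We do not close it: whether the gap equals $4/3$ remains open.

\subsection{Our Techniques}

Let $x_e\in[0,1]$ be the extent to which the LP cuts the edge $e$. The set-based rounding of~\cite{CLLN23}, which adapts an algorithm of Kleinberg and Tardos~\cite{KT02}, cuts $e$ with probability $2x_e/(1+x_e)$. Its ratio is at most $1$ on $-$edges and at most $4/3$ on $+$edges with $x_e\ge1/2$. On $+$edges with small $x_e$ the ratio approaches $2$, and a pivot-based rounding has to compensate. As in~\cite{CLLN23,CCLLNV24,GS26}, we analyze the latter by giving every edge a \emph{budget} and comparing cost with budget on triangles.

\paragraph{Stopping the Set-Based Rounding}
Taking the better of two roundings is analyzed as a random choice between them, so all edges are handed to the pivot-based rounding with the same probability. We instead drive the set-based rounding by exponential clocks (in the style of~\cite{BNS13}) and stop it when each vertex has survived with probability $4/9$. An edge $e$ then survives with probability $(4/9)^{1+x_e}$. The edges that need the second phase are thus the most likely to reach it. Edges with large $x_e$ reach it less often and can be given larger budgets. For a $-$edge with $x_e$ near $1$, the budget is about twice what a random choice with probability $4/9$ would allow.

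\paragraph{A Common Threshold}
The pivot samples an LP cluster $S$ containing it, as in~\cite{CCLLNV24}. The rule of~\cite{GS26} takes the $+$neighbors in $S$ and independently adds close $+$neighbors that $S$ missed. This can add a close neighbor while keeping a distant one that the LP never places with it. Our rule also drops distant $+$neighbors, and it couples all additions and deletions through one random threshold. Two $+$neighbors that the LP never places together are then never both taken. We round $-$neighbors independently, as has been done since~\cite{ACN08}.

\paragraph{A Variance Correction}
Some triangles cost more than their budget. Cao et al.~\cite{CCLLNV24} limited their frequency using the positive semidefiniteness of covariance matrices, and~\cite{GS26} turned this into an explicit weighted variance of the sample $S$. We use the same idea with the unweighted variance of the number of $+$neighbors in the \emph{output} cluster. The resulting expressions are simple enough to reduce to polynomials in one variable.

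\subsection{Further Related Work}

Approximating the problem within $24/23-\eps$ is NP-hard under randomized reductions~\cite{CCLLNV24}. A near-optimal solution of the cluster LP, measured against the integral optimum, can be found in sublinear time~\cite{CCL25}. Local search gives a combinatorial $(1.847+\eps)$-approximation~\cite{CLPTYZ24}. With arbitrary edge weights the problem is equivalent to Multicut~\cite{DEFI06}.

\section{Overall Framework}

The cluster LP has a variable $z_S\ge0$ for every nonempty $S\subseteq V$, subject to $\sum_{S\ni u}z_S=1$ for all $u\in V$. Let $y_{uv}$ be the total weight of the sets containing $u$ and $v$, define $y_{uvw}$ likewise, and let $x_{uv}=1-y_{uv}$. The objective is $\obj(z)=\sum_e\lp_e$, where $\lp_e=x_e$ for $e\in E^+$ and $\lp_e=y_e$ for $e\in E^-$.

The weights of the sets containing $u$ form a probability distribution. Under it, $v\in S$ has probability $y_{uv}$ and $v,w\in S$ has probability $y_{uvw}$. Hence
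\begin{equation}\label{eq:frechet}
\max\{0,\,y_{uv}+y_{uw}-1\}\le y_{uvw}\le\min\{y_{uv},y_{uw},y_{vw}\},
\end{equation}
and in particular $x$ satisfies the triangle inequality. Theorem~\ref{thm:main} relies on one external result.

\begin{theorem}[{\cite[Theorem 1.1]{GS26}}]\label{thm:solve}
For every $\eps>0$, one can deterministically compute in time $2^{\poly(1/\eps)}n^{O(1)}$ a feasible solution $z$ of polynomial support whose value is at most $1+\eps$ times the optimum of the cluster LP.
\end{theorem}

We now define the functions used by the algorithm. For a $+$edge of value $x$, let $t=t(x)$ be the point of $[-\frac12,\frac12]$ nearest to $\frac94(x-\frac12)$, and let
\[
P=\tfrac12-t,\qquad Q=\tfrac12+t,\qquad \beta(t)=\tfrac{25}{36}+1.1\,t+0.48\,t^2 .
\]
A $+$edge is \emph{short} if $x<5/18$. Short edges have $Q=0$, and edges with $x\ge13/18$ have $P=0$. For a $-$edge of value $y$, let
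\[
R=\varphi\big(\tfrac94y\big),\qquad\text{where}\quad \varphi(s)=s-s^2/3\ \text{ for } s\le\tfrac32,\qquad \varphi(s)=\tfrac34\ \text{ for } s\ge\tfrac32 .
\]
The function $\varphi$ is concave and nondecreasing. The budget of an edge is
\[
B_e=\begin{cases}
\max\{0,\ 1.035x-0.044\}& e\in E^+,\ x<5/18,\\
\beta(t)& e\in E^+,\ 5/18\le x\le1/2,\\
\beta(t)+t^2/100& e\in E^+,\ x>1/2,\\
2R& e\in E^-.
\end{cases}
\]
Finally, let $\psi_e=2x_e/(1+x_e)$ for $e\in E^+$ and $\psi_e=y_e/(1+x_e)$ for $e\in E^-$.

\begin{theorem}[Set-based Rounding]\label{thm:set}
Algorithm~\ref{alg:set} outputs a set $V'$ and a clustering of $V\setminus V'$. Each edge $e$ lies inside $V'$ with probability $(4/9)^{1+x_e}$. Conditioned on the opposite event, $e$ is unsatisfied with probability $\psi_e$, however $V'$ is later partitioned.
\end{theorem}

\begin{theorem}[Pivot-based Rounding]\label{thm:pivot}
For every $V'\subseteq V$, Algorithm~\ref{alg:pivot} outputs a clustering of $V'$ in which the expected number of unsatisfied edges inside $V'$ is at most $\sum_{e\subseteq V'}B_e$.
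\end{theorem}

\begin{lemma}\label{lem:budget}
Every edge satisfies $\psi_e+(4/9)^{1+x_e}(B_e-\psi_e)\le1.35\,\lp_e$.
\end{lemma}

Theorem~\ref{thm:set} and Lemma~\ref{lem:budget} are proved in Section~\ref{sec:set}, and Theorem~\ref{thm:pivot} in Section~\ref{sec:pivot}.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Run Algorithm~\ref{alg:set}, and then run Algorithm~\ref{alg:pivot} on $V'$. By Theorems~\ref{thm:set} and~\ref{thm:pivot}, the expected cost is at most the sum over all edges of the left side in Lemma~\ref{lem:budget}. The lower bound on the gap is from~\cite{CCLLNV24}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Instances of optimum $0$ are easy to recognize, so assume that the optimum is at least $1$. Take $z$ from Theorem~\ref{thm:solve}. It suffices to derandomize the two phases with additive loss $O(\eps)$ and then rescale $\eps$.

Let $M=\lceil n^2/\eps\rceil$, and let $\tau'$ be a rational within $1/M$ of $\ln(9/4)$. Replace the clocks of Algorithm~\ref{alg:set} by $M$ independent rounds. Each round processes the set $S$ with probability $\tau'z_S/M$, and otherwise does nothing. Theorem~\ref{thm:set} then holds with survival probability $(1-\tau'(1+x_e)/M)^M=(4/9)^{1+x_e}\pm O(1/M)$. So the cost of the first phase plus the budget inside $V'$ has expectation at most $1.35\,\obj(z)+O(\eps)$. The same formula gives this expectation conditioned on any initial rounds, so we can fix the rounds one at a time without increasing it.

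Section~\ref{sec:pivot} shows that in every iteration of Algorithm~\ref{alg:pivot}, the expected cost is at most the expected budget of the edges removed. The pivot, the sample and the threshold have polynomially many distinct outcomes. Given these, cost and budget are quadratic polynomials in independent coins. Conditional expectations therefore yield a cluster whose cost is at most the budget it removes.
\end{proof}

\paragraph{Numerical Conventions}
In lower bounds, decimal coefficients are exact or rounded in the safe direction. When we call a quadratic positive without further comment, its discriminant is negative. To pass from cubics to quadratics we use, for $s\in[0,1]$ and any real $c$,
\begin{equation}\label{eq:cubic}
2cs^2-c^2s\ \le\ s^3\ \le\ 2s^2-\tfrac54s+\tfrac14 .
\end{equation}
These inequalities say that $s(s-c)^2\ge0$ and $(1-s)(s-\frac12)^2\ge0$.

\section{Set-Based Rounding Procedure}\label{sec:set}

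Throughout this section $\tau=\ln(9/4)=0.81093\ldots$

\begin{algorithm}[h]
\caption{Set-Based Rounding, Stopped at Time $\tau$}\label{alg:set}
\begin{algorithmic}[1]
\State give each $S$ with $z_S>0$ an independent exponential clock of rate $z_S$, and let $V'\gets V$
\For{each $S$ whose clock rings by time $\tau$, in order of ringing}
\State output $S\cap V'$ as a cluster if it is nonempty, and let $V'\gets V'\setminus S$
\EndFor
\State \Return $V'$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
The sets that meet $e$ have total weight $1+x_e$. Those containing both endpoints have weight $y_e$, and the others have weight $2x_e$. The first of these clocks rings after time $\tau$ with probability $(4/9)^{1+x_e}$. The identity of the first set is independent of its ringing time and is distributed proportionally to $z$. If it rings by time $\tau$, the endpoints end up together exactly when it contains both.
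\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:budget}]
We must show that $B_e\le b_e:=\psi_e+(1.35\,\lp_e-\psi_e)(9/4)^{1+x_e}$. For $j\in\{1,2\}$ let
\[
F_j(s)=1.35\exp(\tau s)-j\,\frac{\exp(\tau s)-1}{s}=\sum_{k\ge0}\frac{(\tau s)^k}{k!}\Big(1.35-\frac{j\tau}{k+1}\Big).
\]
Then $b_e=xF_2(1+x)$ for a $+$edge and $b_e=yF_1(2-y)$ for a $-$edge. All coefficients with $k\ge1$ are positive.

\paragraph{$+$edges}
Since $F_2(1)=0.5375>0$, the function $b(x)=xF_2(1+x)$ is a power series in $x$ with nonnegative coefficients. So $b$ and all its derivatives are nonnegative on $[0,1]$. We have $b(1/6)=0.12933\ldots$ and $b'(1/6)=1.03508\ldots$, so convexity gives $b(x)\ge1.035x-0.044$. This settles short edges.

As $b''''\ge0$, the function $b$ lies above its cubic Taylor polynomial at $1/2$. For $x\in[\frac5{18},\frac{13}{18}]$ this reads $b\ge c_0+c_1t+c_2t^2+c_3t^3$, where
\[
c_0=0.69479\ldots,\quad c_1=1.09686\ldots,\quad c_2=0.52911\ldots,\quad c_3=0.10515\ldots
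\]
For $t=-a\in[-\frac12,0]$ we get $b-B_e\ge0.003a+0.049a^2-0.106a^3\ge0.003a-0.004a^2\ge0$. For $t\ge0$ we get $b-B_e\ge0.0003-0.004t+0.039t^2>0$. Beyond $x=13/18$, the budget is constant and $b$ increases.

\paragraph{$-$edges}
The function $F_1$ is convex, with $F_1(5/3)=3.4975\ldots$ and $F_1'(5/3)=3.3805\ldots$ Hence $F_1(2-y)\ge4.6-3.39y\ge\frac92-\frac{27}8y$, which gives $b_e\ge2R$ for $y\le2/3$. Also $F_1(1)=1.7875$ and $F_1'(1)=1.8886\ldots$ Hence $b_e\ge y(3.6-1.9y)\ge\frac32=2R$ for $y\in[2/3,1]$.
\end{proof}

\section{Pivot-Based Rounding Procedure}\label{sec:pivot}

\subsection{Algorithm}

For a $+$edge define
\[
h=\frac{9(1-2|t|)}{9-8|t|}\in[0,1].
\]
As a function of $|t|$, it decreases with slope between $-18/5$ and $-10/9$. It is chosen so that $hx=Q$ when $x\le1/2$, and $hy=P$ when $x\ge1/2$.

\begin{algorithm}[h]
\caption{Pivot-Based Rounding of $V'$}\label{alg:pivot}
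\begin{algorithmic}[1]
\While{$V'\ne\emptyset$}
\State pick a pivot $u\in V'$ uniformly, and let $C\gets\{u\}$
\State sample $S\ni u$ with probability $z_S$, and independently a uniform threshold $\theta\in[0,1)$
\For{each $+$neighbor $v\in V'$ of $u$}
\If{$\theta<h_{uv}$} add $v$ to $C$ if $v\in S$
\Else{} add $v$ to $C$ if $x_{uv}<1/2$
\EndIf
\EndFor
\State add each $-$neighbor $v\in V'$ of $u$ to $C$ independently with probability $R_{uv}$
\State output $C$ as a cluster, and let $V'\gets V'\setminus C$
\EndWhile
\end{algorithmic}
\end{algorithm}

A $+$neighbor thus joins $C$ with probability $P$ and stays out with probability $Q$.

We number the edges of a triangle $uvw$ by $1,2,3$, use these numbers as subscripts, and write $p=y_{uvw}$. Suppose that $i$ and $j$ are $+$edges and that their common endpoint is the pivot. Let $J_{ij}$ be the probability that both other endpoints join $C$, and let $K_{ij}$ be the probability that neither does. Put $h_{ij}=\min\{h_i,h_j\}$.

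\begin{lemma}\label{lem:joint}
If $x_i\le x_j$, then
\begin{align}
K_{ij}&=Q_i-h_{ij}(y_j-p),\label{eq:K}\\
J_{ij}&=\max\{0,P_i+P_j-1\}+h_{ij}\big(p-\max\{0,y_i+y_j-1\}\big).\label{eq:J}
\end{align}
\end{lemma}
\begin{proof}
Let $v$ and $w$ be the other endpoints of $i$ and $j$. When $\theta<h_{ij}$, both follow $S$.

If $y_i+y_j\ge1$, then $x_i\le1/2$ and $h_i\le h_j$. So $v\in C$ whenever $\theta\ge h_{ij}$. This gives $K_{ij}=h_{ij}(1-y_i-y_j+p)$, which is~\eqref{eq:J} because $P_i+P_j\ge1$.

If $y_i+y_j\le1$, then $x_j\ge1/2$ and $h_j\le h_i$. So $w\notin C$ whenever $\theta\ge h_{ij}$. This gives $J_{ij}=h_{ij}p$, which is~\eqref{eq:J} because $P_i+P_j\le1$.

In both cases the event $\{v\notin C,\ w\in C\}$ requires $\theta<h_{ij}$. Its probability is therefore $h_{ij}(y_j-p)$, which proves~\eqref{eq:K}.
\end{proof}

\subsection{Setup for Analysis}

Fix an iteration. An edge inside $V'$ \emph{releases} its budget if it meets $C$. Let $s_u(vw)$ be the expected budget released by $vw$ minus the probability that $vw$ becomes unsatisfied, given that $u$ is the pivot. Every edge releases its budget once. So Theorem~\ref{thm:pivot} follows if $\sum_u\sum_{vw}s_u(vw)\ge0$ in every iteration.

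Given the pivot $u$, let $X_u$ be the number of its $+$neighbors in $C$. If $v$ and $w$ are both $+$neighbors of $u$, let $c_u(v,w)$ be the covariance of the events $v\in C$ and $w\in C$. Otherwise let $c_u(v,w)=0$. Define
\[
T(uvw)=\sum_{\text{three choices of the pivot }u}\Big(s_u(vw)-\tfrac43c_u(v,w)\Big),\qquad
D(u,v)=s_u(uv)-\tfrac23c_u(v,v).
\]
Expanding the variances gives
\[
\sum_u\sum_{vw}s_u(vw)=\sum_{uvw\in\binom{V'}3}T(uvw)+\sum_{u\ne v}D(u,v)+\frac23\sum_u\mathrm{Var}(X_u).
\]

For a $-$edge, $D=2R-R\ge0$. For a $+$edge, $D=B-Q-\frac23PQ$. This equals $B\ge0$ if the edge is short, and otherwise it is at least $\frac1{36}+0.1t+1.14t^2>0$. In particular,
\begin{equation}\label{eq:BQ}
B\ge Q\quad\text{for every $+$edge},\qquad\text{and}\qquad\beta(t)\ge\tfrac12+t .
\end{equation}
It remains to prove the following lemma, which occupies the rest of the paper.

\begin{lemma}\label{lem:triangle}
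Every triangle has $T\ge0$.
\end{lemma}

Since $T$ is nondecreasing in each budget, we may use $\beta(t)$ in place of $B$ for any $+$edge that is not short. We also need the following quantity, defined for two $+$edges:
\[
\Lambda_{ij}=\tfrac43P_iP_j-P_i(1-B_j)-P_j(1-B_i).
\]

\begin{lemma}\label{lem:Lambda}
If $y_i+y_j\le1$, then $\Lambda_{ij}\ge0$.
\end{lemma}
\begin{proof}
If $i$ is short, then $P_j=0$ and $\Lambda_{ij}=B_j-1>0$. The same holds with $i$ and $j$ exchanged. Otherwise both budgets are at least $\frac{25}{36}+1.1t$. As $0\le t_i+t_j\le1$, we have $t_it_j\le(t_i+t_j)/4$. Hence
\[
\Lambda_{ij}\ge\tfrac1{36}+\tfrac{17}{90}(t_i+t_j)-\tfrac{13}{15}t_it_j\ge\tfrac1{36}(1-t_i-t_j)\ge0.\qedhere
\]
\end{proof}

\subsection{Triangles with a $-$edge}

\paragraph{$---$ triangles}
The pivot opposite edge $3$ contributes
\[
2R_3(R_1+R_2-R_1R_2)-R_1R_2\ge R_3(R_1+R_2)-R_1R_2 .
\]
Summing over the pivots gives $T\ge R_1R_2+R_1R_3+R_2R_3\ge0$.

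\paragraph{$+--$ triangles}
Let $1$ be the $+$edge. At each pivot the two decisions are independent, so
\begin{align*}
T&=B_1(R_2+R_3-R_2R_3)-(R_2+R_3-2R_2R_3)+P_1(R_2+R_3)+4Q_1R_2R_3\\
&=(B_1-Q_1)(R_2+R_3-R_2R_3)+(2+3Q_1)R_2R_3 .
\end{align*}
This is nonnegative by~\eqref{eq:BQ}.

\paragraph{$++-$ triangles}
Let $1$ and $2$ be the $+$edges, with $x_1\le x_2$. Write $J=J_{12}$ and $R=R_3$. The pivot opposite the $-$edge contributes $2R(P_1+P_2-J)-J-\frac43(J-P_1P_2)$. The pivot opposite edge $2$ contributes $B_2(P_1+RQ_1)-(P_1+R-2P_1R)$, and the third pivot is symmetric. Therefore
\begin{equation}\label{eq:ppm}
T=\Lambda_{12}-\tfrac73J+RW,\qquad W=4P_1+4P_2-2-2J+B_2Q_1+B_1Q_2 .
\end{equation}
By~\eqref{eq:BQ}, $W\ge2(P_1+P_2-J)+2P_1P_2\ge0$, also when $\beta$ is used in place of $B$. So we may replace $R$ by any lower bound. Since $y_3\ge p$, we take $R=\varphi(\frac94p)$.

\paragraph{Case 1: edge $1$ is short.}
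Here $P_1=1$ and $J=P_2$. Writing $P=P_2$, we get
\[
T\ge2R(1+P)-1-2P+B_2+B_1P,\qquad p\ge1-x_1-x_2 .
\]

Suppose that edge $2$ is short as well, and let $s=x_1+x_2\le5/9$. Then $T\ge4R-3+B_1+B_2$. If $s\le1/3$, then $R=3/4$ and $T\ge0$. Otherwise $T\ge4\varphi(\frac94(1-s))-3+1.035s-0.088$. This is concave in $s$ and positive at $s=1/3$ and $s=5/9$.

If $P=0$, then $T\ge B_2-1>0$. In the remaining case $\frac94y_2=\frac58+P$, so $\frac94p\ge P+\frac58-\frac94x_1$. We use $B_2\ge\beta(\frac12-P)$.
\begin{itemize}
\item If $x_1\le1/5$, then $R\ge\varphi(P+\frac16)$, and
\[
T\ge0.67-1.49P+1.59P^2-\tfrac23P^3\ge0.67-1.49P+0.92P^2>0.
\]
\item If $x_1>1/5$, then $R\ge\varphi(P)$ and $B_1\ge0.16$. By~\eqref{eq:cubic},
\[
T\ge0.364-1.42P+1.81P^2-\tfrac23P^3\ge0.197-0.587P+0.476P^2>0.
\]
\end{itemize}

\paragraph{Case 2: no edge is short.}
Fix $x_1$ and $x_2$. By~\eqref{eq:J}, $J$ is affine and nondecreasing in $p$. So $W$ is affine, nonincreasing and nonnegative, while $R$ is concave and nondecreasing. Hence $T$ is concave on the range $\max\{0,y_1+y_2-1\}\le p\le y_2$, and it suffices to check the endpoints.

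\emph{Case 2a: $p=0$ and $y_1+y_2\le1$.} Then $J=R=0$, and $T=\Lambda_{12}\ge0$ by Lemma~\ref{lem:Lambda}.

\emph{Case 2b: $p=y_1+y_2-1\ge0$.} Then $J=P_1+P_2-1\in[0,1]$ and $\frac94p\ge J$. We take $R=\varphi(J)\le2/3$ and $B_i=\beta(t_i)$. Write $t_1=-J/2-d$ and $t_2=-J/2+d$. For fixed $J$, the expression~\eqref{eq:ppm} is affine in $d^2$, with coefficient
\[
-\tfrac43+0.96+(1-R)(1.72-0.48J)\ge-\tfrac43+0.96+\tfrac{1.24}3>0 .
\]
So we may assume $d=0$, and then
\begin{align*}
T&\ge2R(1+J)-1-\tfrac{10}3J+\tfrac13(1+J)^2+\beta(-J/2)\big(1+J+R(1-J)\big)\\
&\ge0.027+0.172J-0.24J^2+0.538J^3-0.344J^4\\
&\ge0.027+J\,(0.172-0.24J+0.194J^2)>0 .
\end{align*}

\emph{Case 2c: $p=y_2$.} Then $J=P_2$. If $P_2=0$, then $T\ge\Lambda_{12}=P_1(B_2-1)\ge0$. Otherwise $R=\varphi(P_2+\frac58)\ge0.49$. Take $B_i=\beta(\frac12-P_i)$ and note that $\beta'\le1.58$. The derivative of~\eqref{eq:ppm} in $P_1$ is at least
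\[
4R-1+\tfrac43P_2-1.58\big(R+(1-R)P_2\big)>0 .
\]
So we may assume $P_1=P_2=P$, and then
\[
T\ge R\,(6P-2)-\tfrac{13}3P+\tfrac43P^2+2\beta(\tfrac12-P)\big(P+R(1-P)\big).
\]
If $P\ge1/2$, then $R\ge0.7$. Using~\eqref{eq:cubic} with $c=1/2$,
\[
T\ge0.51-1.53P+1.05P^2+0.28P^3\ge0.51-1.6P+1.33P^2>0 .
\]
If $P\le1/2$, then $R\ge0.49+0.42P$ by concavity. Using $P^4\le P^3/2$ and then~\eqref{eq:cubic} with $c=0.4$,
\[
T\ge0.357-1.244P+0.238P^2+2.22P^3-0.404P^4\ge0.357-1.564P+1.838P^2>0 .
\]

\subsection{$+++$ Triangles}

The pivot opposite edge $3$ contributes $B_3(1-K_{12})-(Q_1+Q_2-2K_{12})-\frac43(K_{12}-Q_1Q_2)$. With $\rho_i=\frac23-B_i$, we obtain
\begin{equation}\label{eq:ppp}
T=G+\rho_1K_{23}+\rho_2K_{13}+\rho_3K_{12},\qquad G=\sum_i(B_i-2Q_i)+\frac43\sum_{i<j}Q_iQ_j .
\end{equation}
Order the edges so that $x_1\le x_2\le x_3$. Let $\sigma=x_1+x_2-x_3\in[0,x_1]$ and $\eta=y_3-p$. By~\eqref{eq:frechet} and~\eqref{eq:K}, we have $0\le\eta\le\min\{\sigma,y_3\}$ and
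\begin{equation}\label{eq:Ks}
K_{23}=Q_2-h_{23}\eta,\qquad K_{13}=Q_1-h_{13}\eta,\qquad K_{12}=Q_1-h_{12}(x_3-x_2+\eta).
\end{equation}

\paragraph{Case 1: edge $1$ is short.}
Then $Q_1=K_{12}=K_{13}=0$. If all three edges are short, then $T=B_1+B_2+B_3\ge0$. If exactly two are short, then $x_1+x_2\ge x_3\ge\frac12+\frac49t_3$, and
\[
T=B_1+B_2+B_3-2Q_3\ge0.12-0.44t_3+0.48t_3^2>0 .
\]

Now let edge $1$ be the only short edge. Define $a$ and $b$ by $K_{23}=\frac12-a$ and $Q_2+Q_3-K_{23}=\frac12+b$. By~\eqref{eq:Ks},
\[
a+b=Q_3-Q_2+2h_{23}\eta\le\tfrac94(x_3-x_2)+2\sigma\le\tfrac94x_1 ,
\]
so $B_1\ge0.46(a+b)-0.044$. Moreover $t_2,t_3\in[-a,b]$ and $t_2+t_3=b-a$. For a fixed sum $t_2+t_3$, the quantity $\beta(t_2)+\beta(t_3)+\frac43t_2t_3$ increases with $t_2t_3$, because $\frac43>0.96$. It is therefore smallest at $(t_2,t_3)=(-a,b)$. Substituting in~\eqref{eq:ppp},
\[
T\ge\big(0.46(a+b)-0.044\big)\big(\tfrac12+a\big)+\tfrac1{18}-\tfrac{13}{30}a-\tfrac7{30}b-\tfrac43ab+0.48(a^2+b^2).
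\]
Minimizing over all real $b$ leaves $c_0-c_1a+c_2a^2$ with $c_0>0.0335$, $0<c_1<0.251$ and $c_2>0.542$. This quadratic is positive.

\medskip
From now on no edge is short. Then $\rho_1\ge\rho_2\ge\rho_3$, and $\rho_i<0$ whenever $x_i\ge1/2$. Let $g_i=B_i-\frac43Q_i$, so that
\[
g_i=\tfrac1{36}-\tfrac7{30}t_i+0.48t_i^2\ \text{ if }t_i\le0,\qquad g_i=\big(\tfrac16-0.7t_i\big)^2\ \text{ if }t_i\ge0 .
\]
In both cases $g_i\ge0$. Direct expansion gives the identity
\begin{equation}\label{eq:N}
N:=G+\rho_1Q_2+(\rho_2+\rho_3)Q_1=\tfrac43t_2(t_3-t_1)+g_1P_2+(g_2+g_3)P_1 .
\end{equation}

\paragraph{Case 2: no edge is short and $x_2\ge1/2$.}
Here $N\ge0$ and $\rho_2,\rho_3<0$. By~\eqref{eq:Ks},
\[
T=N-(\rho_1h_{23}+\rho_2h_{13})\eta-\rho_3h_{12}(x_3-x_2+\eta).
\]
So $T\ge0$ if $\rho_1\le0$ or $\eta=0$. As $T$ is affine in $\eta$, we may assume that $\rho_1>0$ and $\eta=\min\{\sigma,y_3\}$.

If $y_1+y_2\le1$, then $\eta=y_3$ and $p=0$. All $J_{ij}$ vanish by~\eqref{eq:J}, and $T=\Lambda_{12}+\Lambda_{13}+\Lambda_{23}\ge0$ by Lemma~\ref{lem:Lambda}.

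Otherwise $\eta=\sigma\le x_1$ and $h_{12}=h_1$, so $T\ge N-\rho_1x_1-\rho_3Q_1$. Put $a=-t_1\in[0,\frac12]$, so that $x_1=\frac12-\frac49a$. We use $t_3\ge t_2\ge0$ together with
\[
g_i\ge\tfrac1{36}-\tfrac7{30}t_i+0.48t_i^2\quad(i=2,3),\qquad-\rho_3\ge\tfrac1{36}+1.1t_3+0.48t_3^2 .
\]
Then $T$ is at least the sum of the following three left sides:
\begin{align*}
\tfrac12g_1+\tfrac1{24}+\tfrac1{36}a-\rho_1x_1&\ge0.069-0.418a+0.86a^2\ge0.018+0.86(a-0.243)^2,\\
\big(\tfrac43a-g_1-\tfrac7{30}P_1\big)t_2+\big(\tfrac43+0.48P_1\big)t_2^2&\ge-0.145t_2+1.57t_2^2\ge-0.004,\\
\big(\tfrac{13}{30}-\tfrac43a\big)t_3+0.48t_3^2&\ge-\max\{0,a-0.325\}^2 .
\end{align*}
Since $0.86(a-0.243)^2\ge(a-0.325)^2$ on $[0.325,0.5]$, the sum is positive.

\paragraph{Case 3: no edge is short and $x_2<1/2$.}
Here $\eta\in[0,\sigma]$ and $h_1\le h_2$, and
\[
T=G+\rho_1(Q_2-h_{23}\eta)+\rho_2(Q_1-h_{13}\eta)+\rho_3h_1(\sigma-\eta).
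\]
If $x_3>13/18$, we lower $x_3$ to $13/18$ and keep $\eta$ fixed. In this expression only $\sigma$ changes. It increases, and $\rho_3<0$, so $T$ does not increase. Thus we may assume that $x_i=\frac12+\frac49t_i$ for all $i$.

\emph{Step 1: eliminating $\eta$.} Let $\Gamma=\rho_1h_{23}+\rho_2h_{13}+\rho_3h_1$, so that $T$ has slope $-\Gamma$ in $\eta$. If $\Gamma<0$, then $\rho_3<0$, and taking $\eta=0$ gives
\begin{equation}\label{eq:end0}
T\ge G+\rho_1Q_2+\rho_2Q_1+\rho_3h_1\sigma .
\end{equation}
If $\Gamma\ge0$, we take $\eta=\sigma$ and claim that
\begin{equation}\label{eq:end1}
T\ge G+\rho_1h_2(x_2-\sigma)+\rho_2h_1(x_1-\sigma).
\end{equation}
For this we need $\rho_1h_{23}+\rho_2h_{13}\le\rho_1h_2+\rho_2h_1$. Equality holds if $h_3\ge h_2$. Otherwise $x_3>1/2$, so $\rho_3<0$, and $\Gamma\ge0$ forces $\rho_1\ge0$. This suffices if $h_3\ge h_1$. If $h_3<h_1$, then $\Gamma=(\rho_1+\rho_2)h_3+\rho_3h_1\ge0$ forces $\rho_1+\rho_2>0$. Hence $(\rho_1+\rho_2)h_3\le(\rho_1+\rho_2)h_1\le\rho_1h_2+\rho_2h_1$.

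\emph{Step 2: making edges $1$ and $2$ equal.} Write $t_1=-m-d$ and $t_2=-m+d$, where $0\le d\le m\le\frac12$. Let the subscript $0$ refer to an edge with $t_0=-m$. Let $G_0$ and $N_0$ be the values of $G$ and $N$ when edges $1$ and $2$ are both replaced by this edge. The replacement preserves $\sigma$, and
\begin{equation}\label{eq:sym}
G=G_0-\tfrac{28}{75}d^2,\qquad\rho_1Q_2+\rho_2Q_1=2\rho_0Q_0+(1.72-0.96m)d^2\ge2\rho_0Q_0+1.24d^2 .
\end{equation}
As $h_1\le h_0$, the bound~\eqref{eq:end0} implies $T\ge G_0+2\rho_0Q_0+\rho_3h_0\sigma$.

To treat~\eqref{eq:end1}, let $\lambda=\sigma/x_0\in[0,1]$. Then
\[
\rho_1h_2(x_2-\sigma)+\rho_2h_1(x_1-\sigma)=(1-\lambda)(\rho_1Q_2+\rho_2Q_1)+\lambda\cdot\tfrac49d\,(\rho_1h_2-\rho_2h_1).
\]
We show that $\rho_1h_2-\rho_2h_1=(\rho_1-\rho_2)h_2+\rho_2(h_2-h_1)$ is at least $0.84d$. With $a=-t_2\in[0,\frac12]$ we have
\[
\rho_1-\rho_2\ge1.24d,\qquad h_2\ge1-2a,\qquad\rho_2\ge0.86a-\tfrac1{36},\qquad\tfrac{20}9d\le h_2-h_1\le7.2d .
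\]
If $\rho_2\ge0$, these give the lower bound $(1.178-0.569a)d\ge0.89d$. If $\rho_2<0$, then $a<0.033$, and they give $(1.24\cdot0.93-0.2)d\ge0.95d$. Since $\frac49\cdot0.84=\frac{28}{75}$, it follows from~\eqref{eq:end1} and~\eqref{eq:sym} that $T\ge G_0+2\rho_0Q_0-2\rho_0h_0\sigma$.

Now put $\ell=m+t_3$ and $k=\frac49h_0=\frac{4(1-2m)}{9-8m}$. Then $h_0\sigma=Q_0-k\ell\ge0$. The inequalities $t_2\le t_3\le\frac12$ and $\sigma\ge0$ give
\[
0\le\ell\le\min\big\{\tfrac12+m,\ \tfrac98-m\big\}.
\]
Whatever the sign of $\Gamma$, we have proved
\begin{equation}\label{eq:two}
T\ge G_0+2\rho_0Q_0-\max\{2\rho_0,-\rho_3\}\,(Q_0-k\ell),\qquad\text{where }\rho_0=-\tfrac1{36}+1.1m-0.48m^2 .
\end{equation}

\emph{Step 3a: $-\rho_3\ge2\rho_0$.} By~\eqref{eq:two}, \eqref{eq:N} and $g_3\ge0$,
\[
T\ge N_0-\rho_3k\ell\ge2g_0\big(\tfrac12+m\big)-\ell\big(\tfrac43m-2\rho_0k\big).
\]
The right side is affine in $\ell$ and positive at $\ell=0$, so it suffices to check the largest $\ell$. For $m\le5/16$ this is $\ell=\frac12+m$, where the value is
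\[
\frac{\frac12+m}{9-8m}\Big(\frac5{18}+m-\frac{88}{15}m^2\Big)>0 .
\]
For $m\ge5/16$ it is $\ell=\frac98-m$, where the value is $m\,(1.92m^2-0.4m-\frac1{18})>0$. In both ranges the sign follows by evaluating at $m=5/16$, using concavity in the first and monotonicity in the second.

\emph{Step 3b: $-\rho_3<2\rho_0$.} Now~\eqref{eq:two} reads $T\ge G_0+2\rho_0k\ell$. Using $B_3\ge\beta(t_3)$,
\[
G_0\ge A+\big(\tfrac{13}{30}-\tfrac{272}{75}m\big)\ell+0.48\ell^2,\qquad A=\tfrac1{12}-1.3m+5.44m^2>0 .
\]
Moreover $8\rho_0-(9-8m)(\frac32m-\frac17)\ge1.063-5.843m+8.16m^2>0$, so $2\rho_0k\ge(1-2m)(\frac32m-\frac17)$. Hence
\[
T\ge A+L\ell+0.48\ell^2,\qquad L=0.29-1.85m-3m^2 .
\]
We distinguish three ranges of $m$.
\begin{itemize}
\item If $m\le0.12$, then $L>0$ and $T>0$.
\item If $0.12\le m\le0.36$, let $\ell_0=\frac{10}3m-0.4$. Then $T\ge(A-0.48\ell_0^2)+(L+0.96\ell_0)\ell$. The first term is at least $0.0065-0.02m+0.106m^2>0$. The coefficient of $\ell$ is $-0.094+1.35m-3m^2$, which is concave and positive at both ends of the range.
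\item If $m\ge0.36$, then $L+0.96\ell\le1.37-2.81m-3m^2<0$ for all $\ell\le\frac98-m$. So the bound is smallest at $\ell=\frac98-m$. By~\eqref{eq:cubic} with $c=0.4$, its value there is at least
\[
1.017-4.752m+4.395m^2+3m^3\ge1.017-5.232m+6.795m^2>0 .
\]
\end{itemize}

This completes the proof of Lemma~\ref{lem:triangle}, and with it the proof of Theorem~\ref{thm:pivot}.

\end{document}
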